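\documentclass[10pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\title[The exact range for isolated boundary singularities]{The exact range of exponents for isolated boundary singularities of semilinear elliptic problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\MM}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\EE}{\mathcal E}
\newcommand{\UU}{\mathcal U}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We consider positive solutions of $\Delta u+u^p=0$ in a half-ball of $\RR^N$, $N\ge4$, which vanish on the flat boundary except at its center. For $p\ge\frac{N+1}{N-1}$ we prove that such a solution can be singular if and only if $p\le\frac{N+1}{N-3}$. Above this exponent the singularity is removable, with no assumption on growth, energy or symmetry. This answers a question of del Pino, Musso and Pacard. At $p=\frac{N+1}{N-3}$, where no homogeneous solution exists, we construct a singularity of a new type, which concentrates along the inner normal and exceeds the scale invariant rate. Removability extends to $k$-dimensional boundary submanifolds for $p>\frac{N-k+1}{N-k-3}$, in convex domains and, up to finitely many exponents, in all smooth domains. We also classify isolated boundary singularities for $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$, without assuming an a priori bound.
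\end{abstract}

\maketitle

\section{Introduction and statement of main results}

Let $\Omega$ be a smooth domain in $\RR^N$, let $S$ be a compact subset of $\partial\Omega$, and let $\UU$ be an open neighborhood of $S$. This paper deals with solutions $u\in C^2(\bar\Omega\cap\UU\setminus S)$ of the Lane-Emden-Fowler problem
\begin{equation}\label{P}
\left\{\begin{array}{rcll}
\Delta u+u^p&=&0\quad&\mbox{in }\Omega\cap\UU,\\
u&>&0&\mbox{in }\Omega\cap\UU,\\
u&=&0&\mbox{on }\partial\Omega\cap\UU\setminus S,
\end{array}\right.
\end{equation}
where $p>1$. A solution which is bounded near $S$ extends to a $C^2$ function up to $S$, and we then say that its singularity is {\em removable}. Otherwise we call it {\em singular}. The model case is
\begin{equation}\label{model}
\Omega=\RR^N_+,\qquad \UU=B(0,1),\qquad S=\{0\}.
\end{equation}

Very weak solutions with zero boundary data are bounded when $p<\frac{N+1}{N-1}$, see Brezis \& Turner \cite{BT} and Quittner \& Souplet \cite{QS}. Del Pino, Musso \& Pacard \cite{DMP} showed that singularities appear precisely at this exponent. They built a singular solution of the model problem for $p=\frac{N+1}{N-1}$, and solutions with prescribed singular sets in bounded domains for $p$ equal or close to this value. They also noted that for $\frac{N+1}{N-1}<p<\frac{N+1}{N-3}$ the model problem has a homogeneous solution
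\begin{equation}\label{hom}
|x|^{-\frac2{p-1}}\,\phi_p(x/|x|).
\end{equation}
Bidaut-V\'eron, Ponce \& V\'eron \cite{BPV} proved that the positive profile $\phi_p$ is unique, and that there is none for $p\ge\frac{N+1}{N-3}$.

Four questions on the half-space were raised in \cite{DMP}. The first one, on fast decay solutions for $p<\frac{N+2}{N-2}$, has been settled by Ao, Katayama \& Wei \cite{AKW} and by Song \& Zou \cite{SZ}. The second one, on Delaunay type solutions for $p=\frac{N+2}{N-2}$, has been addressed by Wang \& Xiong; see the account in \cite{AKW}, and \cite{X} for the local theory. The third one asks for bounded solutions, which are excluded by Chen, Lin \& Zou \cite{CLZ}. The fourth one asks whether singular solutions exist at all for $p\ge\frac{N+1}{N-3}$. Our first result determines exactly when an isolated boundary singularity can occur.

\begin{theorem}\label{t1}
Let $N\ge4$ and $p\ge\frac{N+1}{N-1}$. Problem \eqref{P}--\eqref{model} has a singular solution if and only if
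$$p\le\frac{N+1}{N-3}.$$
\end{theorem}

The cases $p=\frac{N+1}{N-3}$ and $p>\frac{N+1}{N-3}$ are new. They are contained in Theorems \ref{t2} and \ref{t3} below. Throughout the paper we write
$$a=\frac2{p-1},\qquad m=2a+2,\qquad F(u)=\frac{u^{p+1}}{p+1}.$$
Thus $p=\frac{m+2}{m-2}$ is the Sobolev exponent of the real dimension $m$, and $p>\frac{N+1}{N-3}$ means that $m<N-1$.

\subsection{The contrast with interior singularities}
For small exponents, boundary singularities closely imitate interior ones. Theorem \ref{t1} shows where this analogy ends, since an interior point carries the singular solution $c_{p,N}|x|^{-a}$ for every $p>\frac N{N-2}$.

The usual starting point in both settings is the scale invariant bound
\begin{equation}\label{bound}
u(x)\le C|x|^{-a}.
\end{equation}
At a boundary point it was proved in \cite{BPV} for $p<\frac{N+2}{N-2}$, by means of Liouville theorems which are not available for larger $p$. In the supercritical range, \eqref{bound} is a hypothesis in the classification results of \cite{BVV} and \cite{BPV}. The difficulty in Theorem \ref{t1} is that no such bound is given, and the energy is not known to be finite. In fact, \eqref{bound} can fail.

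\subsection{The limiting exponent: concentration along the normal}
Let $p=\frac{N+1}{N-3}$, so that $m=N-1$. Write $x=(y,z)\in\RR^m\times(0,\infty)$ and $r=|y|$. The standard bubbles
$$U_\la(y)=c_m\Big(\frac{\la}{\la^2+r^2}\Big)^a,\qquad c_m=(m(m-2))^{a/2},$$
solve the equation in $\RR^m$.

\begin{theorem}\label{t2}
Let $N\ge4$ and $p=\frac{N+1}{N-3}$. Problem \eqref{P}--\eqref{model} has a solution $u\in H^1\cap L^{p+1}$ such that $u(x)\le CU_{\la(|x|)}(y)$ and
$$u(y,z)=U_{\la(z)}(y)\,(1+o(1))\quad\mbox{as } z\to0,\ r/z\to0 .$$
Here, as $z\to0$,
$$\frac{\la(z)}z\to0,\qquad \frac{z\la'(z)}{\la(z)}\to\begin{cases}2&\mbox{if }N=4,\\ 1&\mbox{if }N\ge5.\end{cases}$$
In particular $z^au(0,z)\to+\infty$, so that \eqref{bound} does not hold.
\end{theorem}

In the variable $-\log|x|$, this solution is an elliptic counterpart of the infinite time bubbling in the critical heat equation found by Galaktionov \& King \cite{GK} and Cort\'azar, del Pino \& Musso \cite{CDM}. The unstable mode of the bubble now produces fast oscillations, as it does for the solutions concentrating along curves in \cite{DMP2}.

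\subsection{Removable singular sets: general statements}
From now on, $S$ is a smooth compact $k$-dimensional submanifold of $\partial\Omega$ without boundary, a finite set if $k=0$, and $n=N-k$.

\begin{theorem}\label{t3}
Let $n\ge4$ and $p>\frac{n+1}{n-3}$. Assume that
\begin{itemize}
\item[(i)] $\Omega$ is convex, or
\item[(ii)] $p$ is none of the numbers $\frac{j+2}{j-2}$, $j=3,\dots,n-2$.
\end{itemize}
Then every solution of \eqref{P} has a removable singularity.
\end{theorem}

By Pohozaev's identity, for these exponents a bounded convex domain carries no positive solution in $C^2(\bar\Omega\setminus S)$ which vanishes on $\partial\Omega\setminus S$. On the other hand, adding $k$ dummy variables to the solutions of Theorem \ref{t1} gives solutions which are singular along a $k$-plane, for $\frac{n+1}{n-1}\le p\le\frac{n+1}{n-3}$.

The same tools remove the hypothesis \eqref{bound} from the classification in \cite{BPV}. When $N=3$ we read $\frac{N+1}{N-3}$ as $+\infty$.

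\begin{theorem}\label{t4}
Let $N\ge3$, $\frac{N+2}{N-2}<p<\frac{N+1}{N-3}$ and $S=\{0\}$, and let $e_N$ be the inner normal at $0$. Every solution of \eqref{P} satisfies \eqref{bound} near $0$. If it is singular, then $s^au(s\,\cdot)$ converges to the function \eqref{hom} as $s\to0$, locally uniformly in $\RR^N_+$.
\end{theorem}

Theorem \ref{t2} is proved in \S2 by a degree argument for a modified problem. The a priori estimates use an adiabatic invariant to control the fast oscillations. Theorems \ref{t3} and \ref{t4} are proved in \S3. The main point there is that the stress tensor of a positive solution is nonnegative, up to lower order terms. We derive this from an infinitesimal version of Brock's continuous Steiner symmetrization \cite{Br}.

\section{The half-space case: proof of Theorem \ref{t2}}

In this section $m=N-1\ge3$, and all functions depend only on $(r,z)$. We set
$$U=U_1,\qquad \Lambda=y\cdot\nabla_y+a,\qquad L_0=\Delta_y+pU^{p-1}.$$
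Recall that $L_0\Lambda U=0$, and that the spectrum of $L_0$ in $L^2(\RR^m)$ consists of $(-\infty,0]$ and one simple eigenvalue $\omega^2>0$. Its normalized eigenfunction $Z$ is radial and decays exponentially. Note also that $\langle f,\Lambda f\rangle=-\langle f,f\rangle$ in $L^2(\RR^m)$.

\subsection{A modified problem}
Let $t=-\log|x|$, and let $\theta$ be the angle between $x$ and the $z$-axis. In order to steer the size of the bubble we add a linear term, and consider
\begin{equation}\label{Pb}
\Delta u+u_+^p+hu=0\ \mbox{ in }\RR^N_+,\qquad u=0\ \mbox{ on }\partial\RR^N_+\setminus\{0\},\qquad h=\frac{\beta(t)}{|x|^2}.
\end{equation}
For $v(t,\theta)=|x|^au(x)$ the equation becomes
\begin{equation}\label{cyl}
v_{tt}-v_t-Av+v_+^p+\beta v=0\quad\mbox{in }\RR\times S^m_+,\qquad A=-\Delta_{S^m}+a(a+1).
\end{equation}
If $u>0$ on the axis, we define $\la$, $\sigma$, $c$ and $\MM$ by
$$u(0,z)=U_{\la(z)}(0),\qquad \sigma=\frac{\la}{z},\qquad c=-\frac{\la'}{\la}=\frac{u_z}{\Lambda u}(0,z),\qquad \MM(t)=\int_{S^m_+}v^2 .$$
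Thus $\frac d{dt}\log\sigma=1+zc$. We look for solutions which satisfy the scale invariant conditions
\begin{gather}
\tfrac78<-z\,c(z)<3,\label{C1}\\
|u(x)|<K_1\,U_{\la(|x|)}(y),\label{C2}\\
z_0\,|u_z-c(z_0)\Lambda u|(x)<K_2\Big(\frac{\la(z_0)+|x-x_0|}{z_0}\Big)^{1/2}U_{\la(z_0)}(y).\label{C3}
\end{gather}
The last one is required for all $x_0=(0,z_0)$ and $|x-x_0|\le z_0/2$. Let
\begin{align*}
\gamma(\beta)&=2\sqrt{1-\beta},&\beta_*&=\tfrac34&&\mbox{if }m=3,\\
\gamma(\beta)&=\tfrac12+\sqrt{\tfrac14-\beta/k_m},&\beta_*&=0&&\mbox{if }m\ge4,
\end{align*}
where $k_4=1$, and $k_m=\|\Lambda U\|_2^2/\|U\|_2^2$ for $m\ge5$. The function $\gamma$ is decreasing and $\gamma(\beta_*)=1$. We fix a small $\ve>0$, so that in particular $\frac78<\gamma<3$ on $I=[-2\ve,\beta_*+2\ve]$. The next two lemmas hold if $K_1$, and then $K_2$, are fixed large enough, depending only on $N$.

\begin{lemma}\label{apriori}
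Let $u_j$ be positive solutions of \eqref{Pb}, with $C^1$ coefficients $\beta_j:\RR\to I$. Assume that they satisfy \eqref{C1}--\eqref{C3} with non-strict inequalities, and that $\sup\sigma_j\to0$.
\begin{itemize}
\item[(a)] We have $u_j(y,z)/U_{\la_j(z)}(y)\to1$ as $j\to\infty$ and $r/z\to0$. For large $j$,
$$C^{-1}\sigma_j^2\le\MM_j\le C\sigma_j,\qquad |\MM_j'|\le C\MM_j ,$$
where $C$ depends only on $N$, $K_1$ and $K_2$.
\item[(b)] If also $\sup|\beta_j'|\to0$, then $zc_j+\gamma(\beta_j)\to0$ uniformly, and the inequalities \eqref{C1}--\eqref{C3} are strict for large $j$.
\end{itemize}
\end{lemma}

\begin{lemma}\label{ode}
Let $v_{\sigma,\beta}(\theta)$ be the regular solution of $Av=v_+^p+\beta v$ with $v(0)=U_\sigma(0)$. If $\beta\le0$, then $v_{\sigma,\beta}(\frac\pi2)>0$. If $\sigma$ is small and $|\beta-\beta_*|\le2\ve$, then:
\begin{itemize}
\item[(a)] $v_{\sigma,\beta}(\frac\pi2)$ has the sign of $\beta_*-\beta$ whenever $|\beta-\beta_*|\ge\ve/2$;
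\item[(b)] if $v_{\sigma,\beta}(\frac\pi2)=0$, then $|x|^{-a}v_{\sigma,\beta}$ is positive and satisfies \eqref{C1}--\eqref{C3}.
\end{itemize}
\end{lemma}

We first deduce the theorem, and prove the lemmas afterwards.

\medskip
\noindent{\bf Conclusion of the proof of Theorem \ref{t2}.}
{\em Step 1: a periodic problem.} Given a small $\delta>0$, choose a smooth nonincreasing function $B$ such that
$$B=\beta_*+\ve\ \mbox{ on }[0,\delta^2],\qquad B=\beta_*-\ve\ \mbox{ on }[\delta,\infty),\qquad |\MM B'(\MM)|\le C/|\log\delta|.$$
Given $t_1>0$ and a much larger number $P$, choose a smooth $P$-periodic function $0\le\zeta\le1$ with $|\zeta'|\le2\delta$. We require that $\zeta=1$ on $[0,t_1]$ and $\zeta=0$ on $J=[t_1+\frac1\delta-P,-\frac1\delta]$. For $s\in[0,1]$ we look for $P$-periodic solutions of \eqref{cyl} with
$$\beta(t)=B(\MM(t))-s(\beta_*+\ve)\zeta(t)\in I .$$
Let $X$ be the space of axially symmetric $C^1$ functions on $(\RR/P\mathbb Z)\times\bar S^m_+$ which vanish on the boundary. Solutions are the fixed points in $X$ of the compact map
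$$\mathcal K_s(v)=(-\partial_t^2+\partial_t+A)^{-1}(v_+^p+\beta v).$$
Nonzero fixed points are positive, because $\beta$ is smaller than the first Dirichlet eigenvalue of $A$. Let $\mathcal O\subset X$ be the open set defined by \eqref{C1}--\eqref{C3} and
$$\sigma_-<\sigma<\sigma_+,\quad \|v\|_{C^1}<R_0,\qquad\mbox{where }\sigma_+=\delta^{1/3},\quad \sigma_-=\tfrac12\delta^3e^{-2P}.$$

We claim that there is no fixed point on $\partial\mathcal O$, provided that $\delta$ is small (independently of $t_1$, $P$ and $R_0$), and that $P$ and then $R_0$ are large. Consider fixed points in $\bar{\mathcal O}$ as $\delta\to0$. Lemma \ref{apriori}(a) gives $\sup|\beta'|\to0$. By part (b), the inequalities \eqref{C1}--\eqref{C3} are strict, and
$$\tfrac d{dt}\log\sigma=1-\gamma(\beta)+o(1).$$
At a point where $\sigma=\sigma_+$ we would have $\MM\ge\delta$, hence $\beta\le\beta_*-\ve$ and $\frac d{dt}\sigma<0$. This is impossible at a maximum.

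At points of $J$ where $\sigma\le\delta^3$ we have $\beta=\beta_*+\ve$, so that $\frac d{dt}\log\sigma$ exceeds a positive constant. Moreover $\frac d{dt}\log\sigma\ge-2$ everywhere. If $P$ is large, periodicity forces $\sigma$ to reach $\delta^3$ in $J$, and it then stays above this value until the end of $J$. Hence
\begin{equation}\label{lower}
\sigma(t)\ge\delta^3e^{-2(t+1/\delta)}\quad\mbox{for }t\ge-1/\delta,
\end{equation}
and $\sigma>\sigma_-$. Finally, \eqref{C2} and elliptic estimates bound $\|v\|_{C^1}$ independently of $R_0$. The claim follows. We now fix $\delta$.

\smallskip
{\em Step 2: the degree.} The map $\mathcal K_0$ commutes with the circle action given by translations in $t$, and $\mathcal O$ is invariant. The Leray-Schauder degree of an $S^1$-equivariant compact perturbation of the identity equals the degree of its restriction to the subspace fixed by the action, see \cite{IMV}. We may therefore consider only functions of $\theta$. By Lemma \ref{ode}(b), all fixed points of this kind with $\sigma_-<\sigma<\sigma_+$ belong to $\mathcal O$.

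Regard $\beta$ as an additional unknown. The fixed point equation splits into two scalar equations and the Volterra equation of the initial value problem, whose solution $v_{\sigma,\beta}$ is unique and nondegenerate. Up to sign, the degree is thus the Brouwer degree of
$$(\sigma,\beta)\longmapsto\Big(v_{\sigma,\beta}(\tfrac\pi2),\ \beta-B\big(\textstyle\int v_{\sigma,\beta}^2\big)\Big)$$
on $[\sigma_-,\sigma_+]\times[\beta_*-2\ve,\beta_*+2\ve]$. The first component has opposite signs on the sides $\beta=\beta_*\pm2\ve$, and it vanishes only where $|\beta-\beta_*|<\ve/2$. At its zeros on the side $\sigma=\sigma_\pm$ we have $B=\beta_*\mp\ve$, so the second component has the sign $\pm$. We can then deform the second component linearly into $2\sigma-\sigma_+-\sigma_-$, and the degree is $\pm1$. Hence $\mathcal K_1$ has a fixed point in $\mathcal O$.

\smallskip
{\em Step 3: removing the modification.} Let $t_1\to\infty$. By \eqref{C2} and \eqref{lower}, a subsequence of these fixed points converges locally to a positive solution $v$ of \eqref{cyl} for $t>0$. It satisfies the non-strict form of \eqref{C1}--\eqref{C3}, and
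$$\beta=B(\MM)-\beta_*-\ve=:-2\Phi'(\MM)\le0 .$$
By \eqref{C2} and gradient estimates, $\int_{S^m_+}(|\nabla_\theta v|^2+v_t^2+v^{p+1})$ is bounded. So is the quantity
$$\int_{S^m_+}\Big(\tfrac12vAv-F(v)-\tfrac12v_t^2\Big)+\Phi(\MM),$$
whose derivative is $-\int v_t^2$. Thus $v_t\in L^2((0,\infty)\times S^m_+)$.

If $\sigma(t_j)$ stayed away from zero along a sequence $t_j\to\infty$, the translates $v(t_j+\cdot)$ would converge, along a subsequence, to a positive stationary solution with $\beta\le0$. Lemma \ref{ode} excludes this. Hence $\sigma\to0$, and so $\beta=0$ for large $t$. After a dilation, $u$ solves \eqref{P}--\eqref{model}. Its energy is at most $C\int_0^\infty e^{-t}dt$.

The remaining assertions follow from the two convergence statements of Lemma \ref{apriori}, applied at $z=1$ to dilations of $u$. Their proofs use the hypotheses only on compact subsets of $\bar\RR^N_+\setminus\{0\}$. \qed

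\subsection{Proofs of the lemmas}

\noindent{\bf Proof of Lemma \ref{apriori}.} By scale invariance it suffices to work near $x_0=(0,1)$, and we may pass to subsequences. We omit the index $j$, and write $\la$ for $\la(1)$ and $d=\la+r$. All estimates are on compact subsets of $\bar\RR^N_+\setminus\{0\}$, where $\la(|x|)$ is comparable to $\la$ by \eqref{C1}.

\smallskip
{\em Step 1: proof of (a).} By \eqref{C2} we have $u^{p-1}\le C\la^2d^{-4}$. Gradient estimates on balls of radius comparable to $d$ give $d|\nabla u|+|\Lambda u|\le CU_\la$, with $C$ independent of $K_2$. Condition \eqref{C3} then gives, near the axis,
\begin{equation}\label{basic}
\begin{gathered}
|u_z-c(z)\Lambda u|\le Cd^{1/2}U_\la,\qquad |u_z|\le CU_\la,\\
|c(z)-c(z')|\le C(\la+|z-z'|)^{1/2}.
\end{gathered}
\end{equation}
Hence $\la^au(\la Y,1+\la s)$ converges to a radial solution in $\RR^m$, independent of $s$. Its value at the origin identifies it as $U$.

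Now let $x=(y,1)$ with $\la\ll r\ll1$. In $B(x_0,\frac12)$ we write $u$ as the sum of the Newtonian potentials of $u^p$ and $hu$, and a harmonic function. The harmonic part is $O(\la^a)$, since $u$ and $u^p$ have $L^1$ norm $O(\la^a)$. The potential of $hu$ is $o(\la^ar^{2-m})$. At scale $r$, the function $\la^{-a}u^p$ concentrates on the axis with density $\int U^p$, and it is dominated by $C\la^{-a}U_\la^p$. So its potential is $(c_m+o(1))r^{2-m}$. Together with gradient estimates, this proves that
\begin{equation}\label{near}
u=U_{\la(z)}+o(U_\la),\qquad \Lambda u=\Lambda U_{\la(z)}+o(U_\la)\qquad\mbox{as }j\to\infty,\ r\to0 .
\end{equation}
Consequently $\MM$ is comparable to $\int_{r<1}U_\sigma^2\,dy$. Since $|\Lambda u+zu_z|\le CU_\la$, the bound for $\MM'$ follows as well.

\smallskip
{\em Step 2: the limit away from the axis.} Assume now that $\beta_j'\to0$, so that $\beta_j$ tends locally to a constant $\beta\in I$. For $\LL=\Delta+pu^{p-1}+h$ we have
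\begin{equation}\label{jac}
\LL u_z=O(u),\qquad \LL\Lambda u=-2u_{zz}+O(u).
\end{equation}
The function $\hat w=u_z-c(z_0)(\Lambda u+(z-z_0)u_z)$ therefore satisfies $\LL\hat w=O(u)$. It is $O(d^{1/2}U_\la)$ on the ball of radius $d/4$ around $(y,z_0)$. Gradient estimates for $u_z$ and $\hat w$ yield
\begin{equation}\label{uzz}
|\Lambda u_z|\le CU_\la,\qquad |u_{zz}|\le Cd^{-1/2}U_\la .
\end{equation}

We may assume that $\la(z)/\la\to\ell(z)$. By \eqref{basic}, $c\to-\ell'/\ell$ locally uniformly. Away from the axis, $\la^{-a}u$ converges in $C^1_{loc}$ to a positive solution of $\Delta\Gamma+\beta|x|^{-2}\Gamma=0$ with zero boundary values. By \eqref{near}, $\Gamma\sim c_m\ell^ar^{2-m}$ as $r\to0$. To find $\ell$ we use Pohozaev's identity in the variable $y$:
\begin{equation}\label{slice}
\int_{|y|<r}(u_{zz}+hu)\Lambda u\,dy=-|S^{m-1}|\Big(r^m\big(\tfrac12u_r^2+F(u)\big)+a\,r^{m-1}uu_r\Big).
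\end{equation}

Let $m=3$ and $\Psi=r\Gamma$. By \eqref{uzz} the left hand side of \eqref{slice} is $O(\la r^{1/2})$, so that $r^2\Gamma_r\Psi_r=O(r^{1/2})$. Hence $\Psi_r\to0$ on the axis. The even extension of $\Psi$ is then a positive solution of $\Psi_{rr}+\Psi_{zz}+\beta|x|^{-2}\Psi=0$ in the half-plane $z>0$, with zero boundary values away from $0$. Its angular Fourier coefficients are bounded by multiples of the first one, which forces all the others to vanish. Since $\ell$ is increasing, only the positive exponent occurs in the first one. Thus $\Psi=c_3z|x|^{\sqrt{1-\beta}-1}$ and $\ell=z^{\gamma(\beta)}$.

Let $m\ge4$. With integrals taken over $|y|<1$, identity \eqref{slice} gives
$$\frac d{dz}\int u_z\Lambda u=-\int u_z^2-\int hu\Lambda u+O(\la^{m-2}).$$
We divide by $\int U_\la^2$, which is much larger than $\la^{m-2}$ and concentrates at $y=0$. By \eqref{basic} and \eqref{near} we obtain $k_m(c\ell^2)'=-k_mc^2\ell^2+\beta z^{-2}\ell^2$ in the limit, that is,
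$$k_m\ell''+\beta z^{-2}\ell=0 .$$
Condition \eqref{C1}, as $z\to0$, excludes the solution $z^{1-\gamma}$. So again $\ell=z^{\gamma}$, with $\gamma=\gamma(\beta)$. For $s>0$, the function $\Gamma(x)-s^{a(2-\gamma)}\Gamma(sx)$ is $o(r^{2-m})$ near the axis. It thus extends across the axis, and it is $O(|x|^{a(\gamma-2)})$ by \eqref{C2}. For small $\ve$ this exponent lies strictly between the two first indicial roots of the half-space, which are close to $-m$ and $1$. Separation of variables shows that the difference vanishes. So $\Gamma$ is homogeneous, and its profile is determined by a linear ODE.

In all cases $\Gamma$ depends only on $\beta$, and $\Lambda\Gamma=-a\Gamma(1+O(r/z))$ near the axis, uniformly for $\beta\in I$. By homogeneity, $|\Gamma_z+\gamma\Lambda\Gamma|\le C|x-x_0|r^{2-m}$ for $|x-x_0|\le\frac12$. We take $K_1$ and $K_2$ so large that $\Gamma$ satisfies the limit forms of \eqref{C2} and \eqref{C3} with the constants $K_1/2$ and $K_2/2$.

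We have shown that $-c(1)\to\gamma(\beta)$, so \eqref{C1} is strict for large $j$. So is \eqref{C2}, by \eqref{near} and the convergence to $\Gamma$. It remains to exclude equality in \eqref{C3}, for $z_0=1$, at a sequence of points $x_j$. Set
$$w=u_z-c(1)\Lambda u,\qquad \varrho=\la+|x_j-x_0| .$$

\smallskip
{\em Step 3: the case where $\varrho$ stays away from $0$.} If $x_j$ stays away from the axis, we contradict the choice of $K_2$. Otherwise $x_j\to(0,z_1)$ with $z_1\ne1$. Then \eqref{basic} and the convergence $c\to-\gamma/z$ give $|w|\le(C|z_1-1|+o(1))U_\la$ at $x_j$, with $C$ independent of $K_2$. This is again a contradiction if $K_2$ is large.

\smallskip
{\em Step 4: the case $\la\ll\varrho\ll1$.} Write $x=x_0+\varrho X$, with $X=(Y,s)$. By \eqref{basic},
$$\varrho^{-1/2}\big(c(1+\varrho s)-c(1)\big)\to q(s)$$
locally uniformly. By \eqref{jac} and \eqref{uzz}, the quotient $\varrho^{-1/2}w/\Lambda u$ converges for $Y\ne0$ to a function $\xi$ such that $|Y|^{2-m}\xi$ is harmonic. We have
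$$|\xi|\le C|X|^{1/2},\qquad |\xi-q(s)|\le C|Y|^{1/2},$$
and equality at $x_j$ implies that $\xi\not\equiv0$. From \eqref{jac} we get
$${\rm div}(\Lambda u\,\nabla w-w\,\nabla\Lambda u)=\partial_z(u_z^2)+O(U_\la^2).$$
Take an axially symmetric test function $\chi(X)$ which is independent of $Y$ near the axis. Then
$$\int w\,\big(\Lambda u\,\Delta_x\chi+2\nabla\Lambda u\cdot\nabla_x\chi\big)\,dx=O(\mathcal I),\qquad \mathcal I=\int_{r<\varrho}U_\la^2\,dy .$$
We divide by $\varrho^{-1/2}\mathcal I$ and pass to the limit. The term containing $\partial_z\Lambda u$ disappears, by \eqref{uzz}.

If $m\ge4$, the integral $\mathcal I$ concentrates on $r\ll\varrho$, and we find $\int q(s)\chi_{ss}(0,s)\,ds=0$. So $q$ is affine, and hence zero. Then $|Y|^{2-m}\xi=O(|Y|^{5/2-m})$ extends to an entire harmonic function, which vanishes by the mean value property.

If $m=3$, we find $\iint\xi\,(\chi_{rr}+\chi_{ss})\,dr\,ds=0$, where now $r=|Y|$. By approximation, this holds for all test functions which are even in $r$. The even extension of $\xi$ is thus harmonic in the plane, and its growth bound makes it zero. Both cases are contradictory.

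\smallskip
{\em Step 5: the case $\varrho=O(\la)$.} The functions $\la^{a-1/2}w(x_0+\la X)$ converge in $C^1_{loc}$ to a solution of
$$W_{ss}+L_0W=0,\qquad |W|\le K_2(1+|X|)^{1/2}U(Y),\qquad W(0)=0 .$$
For $k\notin\{0,\pm\omega\}$ the operator $L_0-k^2$ is invertible on the Schwartz space, smoothly in $k$. So the Fourier transform of $W$ in $s$ is supported in $\{0,\pm\omega\}$. Since $W$ is radial in $Y$ and grows sublinearly,
$$W=g(s)Z-g(0)\frac{Z(0)}{\Lambda U(0)}\Lambda U,\qquad g(s)=\alpha\cos(\omega s+s_*),\quad\alpha\ge0 .$$
Passing to the limit in \eqref{C3} with base points $z_0=1+\la s_0$, we get
$$\sup_{X,\,s_0}\ \frac{|g(s)Z(Y)-g(s_0)Z(0)\Lambda U(Y)/\Lambda U(0)|}{(1+|X-(0,s_0)|)^{1/2}\,U(Y)}\le K_2 .$$
The left hand side equals $C_0\alpha$, where $C_0>0$ depends only on $N$. After a dilation, the same construction applies at any sequence of heights $z_j\in[\frac12,1]$, and it always gives $C_0\alpha\le K_2$. At height $1$ we have equality, by assumption. We will show that the amplitude at height $\frac12$ is strictly larger.

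Fix a radial $\Upsilon\in C_c^\infty(\RR^m)$ with $\langle\Upsilon,Z\rangle=0$ and $\langle\Upsilon,\Lambda U\rangle=1$. For $z\in[\frac12,1]$, the implicit function theorem gives $\bar\la(z)=(1+o(1))\la(z)$ such that $V=\bar\la^au(\bar\la Y,z)$ satisfies $\langle V-U,\Upsilon\rangle=0$. Put $Q=\bar\la^{a+1}u_z(\bar\la Y,z)$, $b=\bar\la'(z)$ and $\partial_s=\bar\la\,\partial_z$. Then
\begin{equation}\label{sys}
V_s=Q+b\Lambda V,\qquad Q_s=b(\Lambda+1)Q-\Delta V-V^p-\bar\la^2hV .
\end{equation}
We work in $|Y|\le\la^{-1/2}$. Below, a function of $Y$ denoted by $o(1)$ tends to zero locally uniformly and is bounded by a fixed polynomial. Restricting products with $Z$ to this ball causes only exponentially small errors.

At any sequence of heights $z_j$, the convergence to $W$ and the bounds \eqref{basic}, \eqref{uzz} give, for some constant $C_1$,
\begin{align*}
Q&=\bar\la c\Lambda V+\sigma^{3/2}\big(g(0)Z+C_1\Lambda U+o(1)\big),\\
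\Delta V+V^p&=-\sigma^{3/2}\big(g'(0)Z+o(1)\big).
\end{align*}
The relations $\langle V_s,\Upsilon\rangle=\langle V_{ss},\Upsilon\rangle=0$ and \eqref{sys} then show that
$$b=O(\la),\qquad V_s=\sigma^{3/2}(g(0)Z+o(1)),\qquad b_s=o(\la^{3/2}).$$
Next compare $V$ with the bubble which has the same value at $Y=0$. Since $\int_0^\infty rU^{p-1}dr<\infty$, Gronwall's lemma for the radial ODE bounds their difference by $C\la^{3/2}(1+|Y|)^2$. By the orthogonality condition, the same bound holds for $V-U$. Any limit $\psi$ of $\sigma^{-3/2}(V-U)$ is radial, solves $L_0\psi=-g'(0)Z$ and is orthogonal to $\Upsilon$. Hence $\psi=-\omega^{-2}g'(0)Z$.

Let $e=\langle V-U,Z\rangle$ and $f=\langle Q,Z\rangle$. The sequence $z_j$ was arbitrary. So, uniformly on $[\frac12,1]$, we have $e,f=O(\la^{3/2})$ and
$$V=U+eZ+o(\la^{3/2}),\qquad Q=-b\Lambda U+fZ+o(\la^{3/2}).$$
We project \eqref{sys} onto $Z$, using $\langle\Lambda U,Z\rangle=0$ and $\langle\Lambda Z,Z\rangle=-1$. This gives
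$$e_s=f-be+o(\la^{5/2}),\qquad f_s=-\omega^2e+R+o(\la^{5/2}),$$
where
$$R=-b^2\langle(\Lambda+1)\Lambda U,Z\rangle-\bar\la^2h(0,z)\langle U,Z\rangle$$
satisfies $R=O(\la^2)$ and $R_s=o(\la^{5/2})$. Set
$$\tilde e=e-R/\omega^2,\qquad \mathcal H=f^2+\omega^2\tilde e^2-b\tilde ef .$$
A direct computation gives $\mathcal H_s=-b\mathcal H+o(\la^4)$, that is,
$$\frac d{dz}(\bar\la\mathcal H)=o(\la^4).$$
At a height $z$ where the amplitude is $\alpha_z$ we have $\mathcal H=\sigma^3(\alpha_z^2+o(1))$, and hence $\la^{-4}\bar\la\mathcal H\to z^{4\gamma-3}\alpha_z^2$. It follows that $\alpha_{1/2}^2=2^{4\gamma-3}\alpha_1^2$. Since $\gamma>\frac34$, we get $C_0\alpha_{1/2}>K_2$. This contradiction completes the proof. \qed

\bigskip
\noindent{\bf Proof of Lemma \ref{ode}.} Let $\tau=\log\tan\frac\theta2\le0$ and $W=v\sin^a\theta$. Then
$$W''-(a^2-\beta\sin^2\theta)W+W_+^p=0 .$$
The function $E=\frac12W'^2-\frac12(a^2-\beta\sin^2\theta)W^2+F(W_+)$ satisfies
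$$E(-\infty)=0,\qquad E'=\beta\sin^2\theta\cos\theta\;W^2 .$$
If $\beta\le0$, then $E\le0$ and $W$ cannot vanish.

Let $\beta>0$. After a first zero, $W$ stays negative, since $\beta$ is below the first eigenvalue of $A$. As $\sigma\to0$ we have $\sigma^av(\sigma\,\cdot)\to U$ in $C^1_{loc}$. Thus $W$ is small and decreasing at $\tau_1=\log\sigma+C$, if $C$ is a large constant. Since $E\ge0$, on $[\tau_1,-C]$ we have
$$-W'/W\ge(a^2-\beta\sin^2\theta-W^{p-1})^{1/2}$$
as long as $W>0$. So $W$ decays exponentially, and the last two terms have bounded integrals. On $[-C,0]$ we use $W''\le a^2W$. We conclude that
\begin{equation}\label{Wb}
W\le C\sigma^ae^{-a\tau}\quad\mbox{on }[\tau_1,0].
\end{equation}
If $W(0)=0$, this gives \eqref{C2}. In that case $-zc=1$ and $u_z-c(z_0)\Lambda u=(\frac1{z_0}-\frac1z)\Lambda u$, so \eqref{C1} and \eqref{C3} hold as well. This proves (b).

Let $m\ge4$ and $\beta\ge\ve/2$, and suppose that $W(0)\ge0$ along a sequence $\sigma\to0$. Then $E(-1)\le C\sigma^{m-2}$, by \eqref{Wb} and the equation. On the other hand, Fatou's lemma gives $\liminf\sigma^{-2}E(-1)\ge C^{-1}\ve\int U^2$. This is positive for $m\ge5$ and infinite for $m=4$, a contradiction.

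Let $m=3$. As long as $W>0$ we have $0\le E\le C\sigma e^\tau$, and hence
$$|(e^{\tau/2}W)'|\le C\sigma^{1/2}(e^\tau+W^4)\quad\mbox{on }[\tau_1,-C].$$
After enlarging the constants which define this interval, $e^{\tau/2}W$ stays above a positive multiple of $\sigma^{1/2}$ on it. So any limit of $\sigma^{-1/2}W$ solves the linear equation, is bounded below by a positive multiple of $e^{-\tau/2}$ near $-\infty$, and has zero energy at $-\infty$. In terms of $v$, it is a positive multiple of $\cos(\theta\sqrt{\beta+1/4})/\sin\theta$. At $\theta=\frac\pi2$ this has the sign of $\frac34-\beta$. \qed

\subsection{Some open questions}

\noindent{\bf Question 1.} The solution of Theorem \ref{t2} is defined in a half-ball. We do not know whether a singular solution exists in the whole half-space when $p=\frac{N+1}{N-3}$.

\medskip
\noindent{\bf Question 2.} Does every isolated boundary singularity with $p=\frac{N+1}{N-3}$ behave as in Theorem \ref{t2}?

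\medskip
\noindent{\bf Question 3.} Our results leave open the exponents excluded in Theorem \ref{t3}(ii), when $\Omega$ is not convex. A possible source of counterexamples is concentration along a plane of dimension $N-m$ which touches $\partial\Omega$ only at the singular point.

\section{The general domain case: proofs of Theorems \ref{t3} and \ref{t4}}

In this section $u$ solves \eqref{P} and is extended by zero outside $\Omega$. We assume that $m<n$, which is the case in both theorems.

\subsection{Local coordinates and the stress tensor}
Let
$$d\mu=(|\nabla u|^2+u^{p+1})\,dx,\qquad T=\big(\tfrac12|\nabla u|^2-F(u)\big){\rm Id}-\nabla u\otimes\nabla u .$$
The tensor $T$ is divergence free. If $\nu$ denotes the outer normal, then
\begin{equation}\label{stat}
\int_\Omega T:DX=-\frac12\int_{\partial\Omega}|\nabla u|^2\,X\cdot\nu\qquad\mbox{for }X\in C^1_c(\UU\setminus S;\RR^N).
\end{equation}
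Taking for $X$ a localized extension of $\nu$, we obtain for small balls $B_{2r}\subset\UU\setminus S$
\begin{equation}\label{rellich}
\int_{\partial\Omega\cap B_r}|\nabla u|^2\le Cr^{-1}\mu(B_{2r}).
\end{equation}

Near $S$ we write $x=q-x_n\nu(q)$ with $q\in\partial\Omega$, and we set $\rho^2=x_n^2+{\rm dist}_{\partial\Omega}(q,S)^2$. Thus $\rho$ is the radial variable in the Fermi coordinates used in \cite{DMP}. The function $\rho^2$ is smooth, and
$$\partial_\nu\rho=0\ \mbox{ on }\partial\Omega\setminus S,\qquad |\nabla\rho|=1+O(\rho),\qquad D^2(\rho^2/2)=\Pi+O(\rho),$$
where $\Pi$ is an orthogonal projection of rank $n$. Moreover $|\{\rho<s\}|\le Cs^n$.

\subsection{Analysis of the stress tensor}
Let $w\in C^2(\bar\Omega)$ be nonnegative, compactly supported and zero on $\partial\Omega$, and extend it by zero. Fix a unit vector $e$ and write $x=(x',z)$, with $z=x\cdot e$. For each $x'$, almost every $c>0$ is a regular value of $w(x',\cdot)$. The set $\{w(x',\cdot)>c\}$ is then a finite union of intervals $I=(z_I^-,z_I^+)$, which we call {\em rods}. Let $M_I$ be the midpoint and $L_I$ the length of $I$. We integrate over rods with the finite measure $dI=\sum_Idx'\,dc$.

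Almost every point where $w_z\ne0$ is an endpoint of exactly one rod. This defines functions $M(x)$ and $L(x)$, and we set $L=0$ at the other points. Given a continuous nonincreasing function $V$, let
$$\dot w=-V(M)\,w_z$$
at endpoints of rods, and $\dot w=0$ elsewhere. This is the variation of $w$ when each rod moves with speed $V(M_I)$. By the area formula, for bounded Borel functions $g$,
\begin{equation}\label{area}
\int\dot w\,g\,dx=\int V(M_I)\,\big[g(x',z_I^+)-g(x',z_I^-)\big]\,dI .
\end{equation}
Let $G_\tau$ be the heat kernel of $\RR^N$, and let
$$\mathcal F_\tau(I,J)=\int_I\int_J\partial_zG_\tau(x-\tilde x)\,d\tilde z\,dz .$$
The next lemma is the infinitesimal form of the fact that Brock's symmetrization decreases the Dirichlet integral. The computation with pairs of intervals follows Carrillo, Hittmeir, Volzone \& Yao \cite{CHVY}.

\begin{lemma}\label{rods}
We have $(V(M_I)-V(M_J))\,\mathcal F_\tau(I,J)\ge0$ for all rods $I$, $J$, and
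$$\limsup_{\tau\to0}\frac1{2\tau}\iint(V(M_I)-V(M_J))\,\mathcal F_\tau\,dI\,dJ\le\int_\Omega\dot w\,\Delta w+\int_{\partial\Omega}\dot w^*|\nabla w|,$$
where $\dot w^*$ is the upper semicontinuous envelope of $\max(\dot w,0)$.
\end{lemma}

\noindent{\bf Proof.} For fixed lengths, $\int_I\int_JG_\tau$ is a nonincreasing function of $|M_I-M_J|$, because it is a convolution of symmetric decreasing functions. Its derivative with respect to $M_I$ is $\mathcal F_\tau$. This proves the first statement.

By \eqref{area} we have $\int\dot w\,w=0$. By the layer cake formula and the antisymmetry of $\mathcal F_\tau$, the expression on the left therefore equals
$$\frac1\tau\int\dot w\,(G_\tau*w-w)=\frac1\tau\int_0^\tau\!\!\int\dot w\;G_s*\Delta w\;dx\,ds .$$
Here the distribution $\Delta w$ is the sum of the function $1_\Omega\Delta w$ and the measure $|\nabla w|\,d\mathcal H^{N-1}$ on $\partial\Omega$. It remains to let $\tau\to0$. \qed

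\medskip
We now show that $T$ is almost nonnegative.

\begin{proposition}\label{pos}
There are constants $b,C>0$ with the following property. Let $0<h,\ve<1$, and let $\mathsf A$ be a compactly supported field of nonnegative symmetric matrices with $|\mathsf A|+h|\nabla\mathsf A|\le1$. Assume that the closed $h$-neighborhood $E$ of its support lies in a fixed small neighborhood of $S$, and does not meet $S$. Then
$$\int_\Omega T:\mathsf A\ \ge\ -\ve\,\mu(E)-C\ve^{-b}h^{-m}|E| .$$
\end{proposition}

\noindent{\bf Proof.} By scaling we may take $h=1$. We may also assume that $\ve$ is small, and it suffices to prove the estimate with $C\ve$ in place of $\ve$. For $\bar x\in{\rm supp}\,\mathsf A$, let
$$B=B_\ve(\bar x),\qquad \chi=(1-|x-\bar x|^2/\ve^2)_+^3,\qquad w=\chi u .$$
We apply Lemma \ref{rods} with $V(M)=\bar z-M$. Since $M=z+\frac12L\,{\rm sign}\,w_z$, we have
$$\dot w=(z-\bar z)w_z+\tfrac12L|w_z|,\qquad |\dot w|\le\ve|\nabla w| .$$
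Integrating $(z-\bar z)w_z\Delta w$ by parts, we find
\begin{equation}\label{key}
\int\big(\tfrac12|\nabla w|^2-w_z^2\big)\ge\frac12\int_\Omega L|w_z|(-\Delta w)-C\ve\int_{\partial\Omega\cap B}|\nabla u|^2 .
\end{equation}
Now $-\Delta w=\varphi w^p-2\nabla\chi\cdot\nabla u-u\Delta\chi$, where $\varphi=\chi^{1-p}$ is convex in $B$. By the area formula and convexity,
$$\frac12\int L|w_z|\,\varphi w^p=\int c^pL_I\,\frac{\varphi(z_I^+)+\varphi(z_I^-)}2\,dI\ge\int c^p\int_I\varphi\,dz\,dI=\int\chi^2F(u).$$
We write $L_e$ for $L$, to display the direction. Then \eqref{key} gives
\begin{equation}\label{Tee}
\int\chi^2\,T(e,e)\ge-C\mathcal R(e)-C\ve\int_{\partial\Omega\cap B}|\nabla u|^2,
\end{equation}
where
$$\mathcal R(e)=\int_B\Big(\frac u\ve+\frac{L_e}\ve|\nabla w|\Big)\Big(|\nabla u|+\frac u\ve\Big).$$

We claim that the average of $\mathcal R$ over the unit sphere satisfies
\begin{equation}\label{avg}
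\overline{\mathcal R}\le\ve^N\mu(B)+C\ve^{-b}|B| .
\end{equation}
Testing the equation with the first eigenfunction of a ball $B_{2t}\subset\Omega$ shows that the mean of $u$ over $B_t$ is at most $Ct^{-a}$. Hence $|\{u>K\}\cap B|\le Ct+Ct^{-a}/K$ for all small $t$. For large $K$, this measure is thus at most $CK^{-1/(1+a)}$. In polar coordinates centered at $x$ we have
$$\int_{S^{N-1}}L_e(x)^N\,de\le C\,|\{w>w(x)\}| .$$
So the average of $L_e(x)^2$ is at most $CK^{-2/(N(1+a))}$ wherever $w(x)>K$. On the remaining set we use $L_e\le2\ve$ and
$$\int_{\{w\le K\}}|\nabla w|^2\le K\int_\Omega|\Delta w|\le CK\int_B\big(u^p+\ve^{-1}|\nabla u|+\ve^{-2}u\big).$$
Take for $K$ a large power of $1/\ve$. The functions $u$, $u^2$, $u^p$ and $|\nabla u|$ are of lower order than $|\nabla u|^2+u^{p+1}$, so \eqref{avg} follows from Young's inequality.

Every direction $e$ is within distance $\ve$ of a direction $e'$ with $\mathcal R(e')\le C\ve^{1-N}\overline{\mathcal R}$. Since $|T(e,e)-T(e',e')|\le2\ve|\nabla u|^2$, the matrix $\int\chi^2T$ is bounded below by
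$$-C\Big(\ve\mu(B)+\ve\int_{\partial\Omega\cap B}|\nabla u|^2+\ve^{-b}|B|\Big){\rm Id},$$
with a larger $b$. We contract with $\mathsf A(\bar x)$, integrate in $\bar x$ and divide by $\int\chi^2$. The resulting mollification of $\mathsf A$ differs from $\mathsf A$ by $O(\ve)$, and the boundary term is controlled by \eqref{rellich}. \qed

\begin{proposition}\label{energy}
If $0\le\gamma<n-m$, then $\rho^{-\gamma}$ is $\mu$-integrable near $S$. In particular, $u$ has finite energy near $S$.
\end{proposition}

\noindent{\bf Proof.} Fix a small $r_0$ and let $\mathcal G(s)=\int_{\{s<\rho<r_0\}}\rho^{-\gamma}d\mu$. Let $s<r_0/2$ and $h\le s/10$. Choose a standard cut-off function $\eta(\rho)$ which increases from $0$ to $1$ on $[s-h,s]$, equals $1$ on $[s,r_0]$ and vanishes beyond $2r_0$. The field $X=\eta\rho^{1-\gamma}\nabla\rho$ is tangent to $\partial\Omega$, so that $\int T:DX=0$. We have
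\begin{align*}
T:DX\ \ge\ &\eta\rho^{-\gamma}\Big[(n-\gamma)\big(\tfrac12|\nabla u|^2-F(u)\big)-|\nabla u|^2-C\rho\,(|\nabla u|^2+u^{p+1})\Big]\\
&+\eta'\rho^{1-\gamma}\,T(\nabla\rho,\nabla\rho).
\end{align*}
Since $\Delta u^2=2(|\nabla u|^2-u^{p+1})$, the first two terms in the bracket add up to
$$c_1(|\nabla u|^2+u^{p+1})+c_2\Delta u^2,\qquad 2c_1=\frac{n-\gamma}m-1>0 .$$
We integrate the term $\Delta u^2$ by parts twice. We then use $t^{-2}u^2\le\vartheta u^{p+1}+C_\vartheta t^{-m}$, with $t=\rho$ or $t=h$, and $\int\rho^{-m-\gamma}dx<\infty$. On the shell $s-h\le\rho\le s$ we have $\eta'\ge0$. There we apply Proposition \ref{pos} to a multiple of $\eta'\rho^{1-\gamma}\nabla\rho\otimes\nabla\rho$, with $\ve$ a small multiple of $h/s$. For every $\vartheta>0$ we obtain
$$\mathcal G(s)\le\vartheta\,\mathcal G(s-3h)+C_\vartheta\big(1+(s/h)^{b'}s^{n-m-\gamma}\big),$$
where $b'=b+m+1$. Choose $\vartheta<2^{-b'}$, and iterate with $h_i=2^{-i}s/20$, $s_0=s$ and $s_{i+1}=s_i-3h_i$. All the $s_i$ exceed $s/2$, and $\mathcal G(s/2)$ is finite. Hence $\mathcal G(s)\le C$, independently of $s$. \qed

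\subsection{Proof of Theorems \ref{t3} and \ref{t4}}
Under the assumptions of Theorem \ref{t3} we have $n-m>1$. Proposition \ref{energy} then gives
\begin{equation}\label{small}
\mu(\{\rho<s\})=o(s)\quad\mbox{as }s\to0 .
\end{equation}

\medskip
\noindent{\bf Proof of Theorem \ref{t3}, case (i).} We prove an inequality which, for regular solutions, follows from moving planes \cite{DLN}. That method cannot be started at a singular point, and we use Lemma \ref{rods} instead.

Take a point of $S$ as the origin, and let $e$ be the inner normal there, so that $\Omega\subset\{z>0\}$. Let $\chi_1(x')$ be a cut-off function supported in $\UU\cap\{z=0\}$, and equal to $1$ on an open set $G\supset S\cap\{z=0\}$. At every point of $\bar\Omega\cap\{z=0\}$ the inner normal is $e$. By Hopf's lemma and compactness, for small $\delta$ the set
$$D=\{x\in\bar\Omega\ /\ x'\in{\rm supp}\,\chi_1,\ z\le4\delta\}\subset\UU$$
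has the following two properties. First, $\nu\cdot e<0$ on $D\cap\partial\Omega$. Second, the points of $D$ with $x'\notin G$ do not belong to $S$, and $u_z>0$ at these points.

Let $\chi_2(z)$ be a cut-off function equal to $1$ for $z\le3\delta$ and to $0$ for $z\ge4\delta$. Let $\eta=\eta(\rho/s)$ be one equal to $0$ for $\rho\le s$ and to $1$ for $\rho\ge2s$. We apply Lemma \ref{rods} with
$$w=\eta\chi_1\chi_2u,\qquad V(M)=(\delta-M)_+ .$$
The boundary term vanishes, because $w_z>0$ near every boundary point where $\nabla w\ne0$. A rod with $M_I<\delta$ lies in $\{z<2\delta\}$. For small $s$ it lies over $G$, since $w$ is nondecreasing up to height $3\delta$ on the other lines. Near such rods we have $w=\eta u$ and
$$\Delta w=-\eta^{1-p}w^p+2\nabla\eta\cdot\nabla u+u\Delta\eta .$$
By \eqref{area},
$$\Big|\int\dot w\,\eta^{1-p}w^p\Big|\le\delta\int|\nabla\eta^{1-p}|\,F(w)\le C\int|\nabla\eta|\,u^{p+1}.$$
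For the other terms we use $|\dot w|\le\delta|\nabla w|$ and $s^{-2}u^2\le u^{p+1}+s^{-m}$. By \eqref{small},
\begin{equation}\label{zero}
\int_\Omega\dot w\,\Delta w\le Cs^{-1}\mu(\{\rho<2s\})+Cs^{n-m-1}\to0\quad\mbox{as }s\to0 .
\end{equation}

Consider a vertical line over a point $x'\in G$, which enters $\Omega$ at a point $(x',z_0)\notin S$ with $z_0<\delta$. We claim that
\begin{equation}\label{mono}
u(x',z)\le u(x',\delta)\quad\mbox{for }z_0<z<\delta .
\end{equation}
If not, this line carries a rod contained in $\{z<\delta\}$. The neighboring rods form a $C^1$ family $z^\pm(x',c)$, parametrized by a small ball $\mathcal V\subset\RR^N$ and independent of $s$ when $s$ is small. In Lemma \ref{rods} we keep only the pairs of rods in this family, and we write the difference of their parameters as $\sqrt\tau\,\xi$. Let $\Phi$ be a primitive of the one-dimensional heat kernel at time $1$. By Fatou's lemma, the left hand side is at least a positive multiple of
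$$\int_{\mathcal V}\int_{\RR^N}e^{-|\xi'|^2/4}\,(\nabla M\cdot\xi)\,\big[\Phi(\nabla z^+\!\cdot\xi)-\Phi(-\nabla z^-\!\cdot\xi)\big]\,d\xi\,dx'\,dc .$$
Since $2M=z^++z^-$, the integrand is positive wherever $\nabla M\cdot\xi\ne0$. By \eqref{zero}, $M$ is constant on $\mathcal V$.

Thus $u(x',z)=u(x',2M-z)$ for $z$ in an open interval. As $u$ is real analytic in $\Omega\cap\UU$, this identity holds on all of $(z_0,2M-z_0)$. Letting $z\to z_0$, we find an interior zero of $u$, which is impossible. This proves \eqref{mono}. The lines considered are dense, so $u$ is bounded near the origin. \qed

\bigskip
For the remaining statements we assume that $m$ is not an integer, and we set $\kappa=N-m$. We treat together the two situations
$$\mbox{(A)}\quad n-m>1,\qquad\qquad\mbox{(B)}\quad S=\{0\}\ \mbox{ and }\ 0<\kappa<1 .$$
In case (A), a cut-off argument based on \eqref{small} shows that $|\nabla u|\in L^2(\partial\Omega)$ near $S$, and that \eqref{stat} and \eqref{rellich} hold across $S$. In case (B), finiteness of the energy gives \eqref{stat} for the fields $\chi(|x|)x$. A dyadic sum of \eqref{rellich} gives in this case $\int_{\partial\Omega\cap B_r(0)}|x|^2|\nabla u|^2\le Cr\mu(B_{2r}(0))$.

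We consider small balls $B_r=B_r(x_1)$, with $x_1\in\bar\Omega$ close to $S$. In case (B) we require that $x_1=0$ or $r\le|x_1|/20$. Following Pacard \cite{Pa}, we define
$$\Theta=r^{-\kappa}\mu(B_r),\qquad H=r^{-\kappa}\int_{B_r}u^{p+1},\qquad Y=r^{-\kappa-1}\int_{\partial B_r}u^2,$$
\begin{equation}\label{E}
\EE(x_1,r)=r^{-\kappa}\int_{B_r}\big(\tfrac12|\nabla u|^2-F(u)\big)+\frac a2\,Y=\frac1m\,H+\frac r4\,Y' .
\end{equation}
The second expression follows by testing the equation with $u$. From \eqref{stat} we get
\begin{equation}\label{dE}
\EE'=r^{-\kappa-2}\int_{\partial B_r}\big((x-x_1)\cdot\nabla u+au\big)^2+\frac{r^{-\kappa-1}}2\int_{\partial\Omega\cap B_r}|\nabla u|^2\,(x-x_1)\cdot\nu .
\end{equation}

\begin{lemma}\label{eps}
On these balls $\Theta$ and $\EE$ are uniformly bounded, and the last term in \eqref{dE} is bounded below. There is $\ve_0>0$ such that, if $r\le\ve_0$ and $\EE(x_1,r)\le\ve_0$, with $x_1\ne0$ in case {\rm(B)}, then $u\le Cr^{-a}$ in $B_{r/64}(x_1)$.
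\end{lemma}

\noindent{\bf Proof.} Let $\alpha=\frac2{p+1}<1$. The inequalities of Caccioppoli and H\"older and the trace inequality give
$$\Theta(r)\le C(H+H^\alpha)(2r),\qquad \int_{r/2}^{r}Y\,\frac{ds}s\le CH(r)^\alpha,\qquad Y+|\EE|\le C(\Theta+\Theta^\alpha).$$
Since $(x-x_1)\cdot\nu\ge-C|x-x_1|^2$ on $\partial\Omega$, the last term in \eqref{dE} is at least $-C\Theta(2r)$. Averaging \eqref{E} against a smooth bump function on $(2r,4r)$, we also find
$$H(2r)\le C\sup_{[2r,4r]}\EE_++CH(4r)^\alpha .$$
So $\Theta^*=\sup_{[r,r_0]}\Theta$ satisfies $\Theta^*\le C'+Cr_0\Theta^*+C(\Theta^*)^\alpha$, where $C'$ is controlled by $\Theta(2r_0)$. For small $r_0$ this bounds $\Theta^*$. In case (B) we apply this first at the origin, and then at $x_1\ne0$ with $r_0$ comparable to $|x_1|$. The first assertion follows.

Now let $r\le\ve_0$ and $\EE(x_1,r)\le\ve_0$. Then $\EE\le\ve:=C\ve_0$ on $(0,r)$. Given $s\le r$, we integrate \eqref{E} in the variable $\log r$, over an interval of length $\ve^{-1/2}$ which ends at $\log s$. Since $Y$ is bounded, $H\le C\ve^{1/2}$ somewhere in this interval. Hence $Y\le C\ve^{\alpha/2}$ at a nearby smaller radius. Since $rY'\le4\ve$, it follows that $Y(s)\le C\ve^{\alpha/2}$. By \eqref{E} again, $H$ and $\Theta$ are small at all radii below $r/4$.

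In particular $\EE(x_2,r/8)$ is small for $x_2\in\bar\Omega\cap B_{r/8}(x_1)$, and the same argument applies at $x_2$. Thus $\mathcal W=u^{p-1}1_{B_{r/32}(x_1)}$ has a small Morrey norm
$$\|\mathcal W\|=\sup_{B_s}\Big(s^{m-N}\int_{B_s}\mathcal W^{m/2}\Big)^{2/m}.$$
Since $1<\frac m2<\frac N2$, the Fefferman-Phong inequality \cite{Fe} gives $\int\mathcal W\psi^2\le C\|\mathcal W\|\int|\nabla\psi|^2$. The extension of $u$ by zero is an $H^1$ subsolution of $-\Delta u=\mathcal Wu$ in $B_{r/32}(x_1)$. If $\ve_0$ is small, finitely many steps of Moser's iteration bound $u$ in $L^q$ for some $q>N(p-1)/2$. The pointwise bound follows from linear theory. \qed

\bigskip
\noindent{\bf Proof of Theorem \ref{t3}, case (ii), and of Theorem \ref{t4}.} These statements fall under (A) and (B) respectively, and in both of them $m$ is not an integer. Take a point of $S$ as the origin, with inner normal $e_N$. Let $r_j\to0$ and $u_j(x)=r_j^au(r_jx)$. By Lemma \ref{eps} and \eqref{dE}, a subsequence converges weakly in $H^1_{loc}\cap L^{p+1}_{loc}$ to a homogeneous function $u_\infty=|x|^{-a}\phi(x/|x|)$. Here $\phi\in H^1_0\cap L^{p+1}(S^{N-1}_+)$ is a nonnegative weak solution of
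\begin{equation}\label{phi}
-\Delta_{S^{N-1}}\phi+a(N-2-a)\phi=\phi^p .
\end{equation}

We show that the convergence is strong, as Wang \& Wei \cite{WW} do in the interior. The identity $\Delta u^2=2(|\nabla u|^2-u^{p+1})$ holds for $u_j$ and for $u_\infty$. Hence $|\nabla u_j|^2$ and $u_j^{p+1}$ have the same defect measure $\mu_0$. We have $\mu_0(B_r)\le Cr^\kappa$. For $x\in{\rm supp}\,\mu_0\setminus\{0\}$, the quantity
$$\EE[u_\infty](x,r)+\frac1m\,r^{-\kappa}\mu_0(B_r(x))$$
is nondecreasing for small $r$. It is at least $\ve_0$, since otherwise the functions $u_j$ would be uniformly bounded near $x$. The first term tends to $0$ with $r$ for $\mathcal H^\kappa$-almost every $x$, because the energy density of $u_\infty$ is locally integrable. So $\lim_{r\to0}r^{-\kappa}\mu_0(B_r(x))$ exists, and is positive and finite, for $\mu_0$-almost every $x$. By Marstrand's theorem \cite[Theorem 14.10]{Ma}, a nonzero Radon measure can have this property only if $\kappa$ is an integer. Thus $\mu_0=0$.

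In case (A) we use \eqref{stat} for $u_j$ with $X=\chi(|x|)e_N$, where $\chi$ is a nonincreasing cut-off function equal to $1$ near $0$. For large $j$ the right hand side is nonnegative. We pass to the limit, and eliminate $F(\phi)$ by testing \eqref{phi} with $\theta_N\phi$, where $\theta=x/|x|$. The result is
$$0\le\int T[u_\infty]:DX=\frac1m\int_0^\infty\chi'(r)\,r^{\kappa-1}dr\int_{S^{N-1}_+}\theta_N\Big(|\nabla\phi|^2+\frac{a(N-1)}2\,\phi^2\Big).$$
This is a weak form of the Pohozaev identity in \cite{BPV}, and it forces $\phi=0$. Hence $\EE(0,r_j)\to0$, and $u$ is bounded near the origin by Lemma \ref{eps}. This completes the proof of Theorem \ref{t3}.

In case (B), equation \eqref{phi} is subcritical, so $\phi$ is bounded. Given points $x_j\to0$, take $r_j=|x_j|$ and assume that $x_j/r_j\to\xi$. For a small fixed $s$ we have $\EE[u_\infty](\xi,s)<\ve_0$. By strong convergence and Lemma \ref{eps}, the sequence $|x_j|^au(x_j)$ is bounded. This proves \eqref{bound}, and shows that $u_j\to u_\infty$ uniformly on annuli.

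By \cite[Theorem 1.1]{BPV}, $\phi$ is either $0$ or $\phi_p$. The limit of $\EE(0,r)$ as $r\to0$ exists, and it is zero in the first case and positive in the second. So the same alternative holds for all sequences $r_j$. If $\phi=0$, then $u=o(|x|^{-a})$. The Morrey norm of $u^{p-1}$ is then small near the origin, and $u$ is bounded, as at the end of the proof of Lemma \ref{eps}. \qed

\end{document}
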